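# Kodaira vanishing and rigidity for the moduli space of smooth curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pairs $(g,n)$ for which the moduli stack $\mathcal M_{g,n}$ of smooth curves is infinitesimally rigid. In particular, $\mathcal M_g$ and all its finite étale covers are rigid for $g\ge4$, while $\mathcal M_3$ is not. More generally, we show that in degrees less than $g-2$ the coherent cohomology of $\mathcal M_g$ behaves like that of a projective manifold: it is finite-dimensional for vector bundles, satisfies Kodaira–Akizuki–Nakano vanishing, and computes Hodge numbers. The range is sharp: every nonzero vector bundle has infinite-dimensional $H^{g-2}$.

## 1. Introduction

We work over $\mathbb C$. Varieties are irreducible, and coherent cohomology and deformations are algebraic. We write $M_{g,n}$ for the coarse space of $\mathcal M_{g,n}$. A smooth separated Deligne–Mumford stack $\mathcal M$ is *rigid* if it has no nontrivial first-order deformations, that is, if $H^1(\mathcal M,T_{\mathcal M})=0$. All its deformations over local Artin rings are then trivial.

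### Previous results

Hacking [Ha] proved that the compactification $\overline{\mathcal M}_{g,n}$ is rigid, confirming a prediction of Kapranov; see [FM] for extensions. His proof uses Kodaira vanishing on a proper stack. Codogni, González-Alonso and Torelli [CGT] proved infinitesimal rigidity of the Torelli, Prym, spin and covering *morphisms*. They record as open the rigidity of the stacks themselves: $\mathcal M_g$, $\mathcal M_{g,n}$, and the Prym and spin covers $\mathcal R_g$ and $\mathcal S_g$.

The results of [CGT] are vanishing theorems for $H^0$. They rest on the fact that the boundary of the Satake compactification has codimension two. So does the theorem of Favale, Pirola and Torelli [FPT] that $\mathcal M_g$ has no holomorphic 1-forms for $g\ge5$, which was extended to certain covers in [FNPT]. The case of $p$-forms is posed as a problem in [FPT]. Codimension two alone gives no control of $H^1$, not even finiteness.

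In higher degrees, Fullarton and Putman [FuP] proved that the coherent cohomological dimension of $M_g$ is at least $g-2$. A conjecture of Looijenga predicts equality, which is known for $g\le5$ [FoP].

### New results

**Theorem A (rigidity).**

1. Let $g\ge2$ and let $\mathcal M\to\mathcal M_{g,n}$ be a finite étale cover. Then $H^i(\mathcal M,T_{\mathcal M})=0$ for $i<g-2$ if $n=0$, and for $i<g-1$ if $n\ge1$.
2. Let $2g-2+n>0$. The stack $\mathcal M_{g,n}$ is rigid unless $(g,n)=(3,0)$, or $g=2$ and $n\ge2$. In these exceptional cases $H^1(\mathcal M_{g,n},T)$ is infinite-dimensional.
3. The coarse space $M_g$ has no nontrivial first-order deformations for $g\ge5$.

Thus for $g\ge4$ the stacks $\mathcal M_g$, $\mathcal R_g$ and $\mathcal S_g$ are rigid. So is the cover attached to any finite-index subgroup of the mapping class group.

Part (1) follows from a general vanishing theorem. For $g\ge2$ put
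$$q(g,0)=2g-1,\qquad q(g,n)=2g-2+n\quad(n\ge1).$$

**Theorem B (vanishing).** Let $g\ge2$. Let $U$ be a smooth quasi-projective variety with a proper morphism to $M_{g,n}$, and let $L$ be a line bundle on $U$. Put $c=\dim U-q(g,n)$.

1. If $L$ is ample, then $H^i(U,\Omega_U^p\otimes L^{-1})=0$ for $p+i<c$.
2. If a positive power of $L$ extends to a nef and big line bundle on some projective compactification of $U$, then $H^i(U,L^{-1})=0$ for $i<c$.

**Theorem C (finiteness and Hodge theory).** Let $g\ge3$ and let $\mathcal M\to\mathcal M_g$ be a finite étale cover.

1. For every vector bundle $\mathcal V$ on $\mathcal M$ and every $i<g-2$, the space $H^i(\mathcal M,\mathcal V)$ is finite-dimensional.
2. For every vector bundle $\mathcal V\ne0$, the space $H^{g-2}(\mathcal M,\mathcal V)$ is infinite-dimensional.
3. For $p+i<g-2$ there is a canonical isomorphism $H^i(\mathcal M,\Omega^p)\cong\operatorname{gr}_F^pH^{p+i}(\mathcal M,\mathbb C)$, where $F$ is Deligne's Hodge filtration.

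**Corollary D.**

1. In total degrees $p+i\le\min\{g-3,(2g-2)/3\}$,
$$\bigoplus_{p,i}H^i(\mathcal M_g,\Omega^p)\cong\mathbb C[\kappa_1,\kappa_2,\dots],\qquad \kappa_j\in H^j(\mathcal M_g,\Omega^j).$$
In particular, $\mathcal M_g$ has no nonzero holomorphic $p$-forms for positive $p$ in this range.
2. For $g\ge2$, the maximal dimension of a closed affine subvariety of $M_g$ is $2g-1$. It is attained by the hyperelliptic locus.

We do not prove Looijenga's conjecture, which concerns the degrees above $g-2$. Together with our results, it would say that the cohomology of $T_{\mathcal M_g}$ is concentrated in the single degree $g-2$.

### Method

Assign to a stable curve the *level* $\sum(2g_v-1)$, summed over its components of positive geometric genus $g_v$. We show that the conormal bundle of the boundary of $\overline{\mathcal M}_g$ is positive along each level set (§3). We also prove a Kodaira-type theorem for divisors that are positive on each of $q+1$ level sets, with a loss of $q$ degrees (§2). Levels run from $0$ to $2g-1$, and $(3g-3)-(2g-1)=g-2$.

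Counting strata in this way is inspired by the affine stratification number of Roth and Vakil [RV]. Our positivity condition implies $q$-ampleness in the sense of Totaro [To]. But $q$-ampleness alone does not imply Kodaira vanishing [Ot]; see [GK] for other conditions under which it does.

## 2. Vanishing for divisors that are ample on strata

### 2.1. Level functions

Divisors are $\mathbb Q$-Cartier $\mathbb Q$-divisors, and positivity refers to their classes in $\operatorname{Pic}\otimes\mathbb Q$. On a variety that need not be complete, a divisor is *semiample* if a positive multiple is globally generated. It is *ample* if sections of a positive multiple define an immersion into projective space. Ampleness is preserved by small perturbations and by adding a semiample divisor.

We will use the following descent property.

**(N)** If $V'\to V$ is a finite surjection of varieties, $V$ is normal, and the pullback of a divisor $N$ is semiample, then $N$ is semiample.

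Indeed, given $v\in V$, take a section of a multiple of $N$ on $V'$ that vanishes at no point over $v$. Its norm does not vanish at $v$.

A *level function* on a projective scheme $Y$ is a bounded function $\ell:Y\to\mathbb Z_{\ge0}$ such that every set $Y_j=\{\ell\le j\}$ is closed. We also write $\ell$ for its pullback under any morphism.

**Definition.** A divisor $N$ on $Y$ is

* *$\ell$-semiample* if its pullback is semiample for every morphism $V\to Y$ from a normal variety on which $\ell$ is constant;
* *$\ell$-ample* if it is the sum of an ample and an $\ell$-semiample divisor;
* *$\ell$-nef* if $N+H$ is $\ell$-ample for every ample $H$.

The following properties follow directly from the definitions.

* The $\ell$-ample classes form a convex cone that is stable under small perturbations.
* The sum of an $\ell$-ample and an $\ell$-nef divisor is $\ell$-ample. Sums of $\ell$-nef divisors are $\ell$-nef.
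* $\ell$-ample implies $\ell$-semiample, which implies $\ell$-nef.
* Pullback by a morphism $f:Y'\to Y$ of projective schemes preserves $\ell$-semiampleness and $\ell$-nefness. For the latter, write $f^*N+H'=f^*(N+\epsilon H)+(H'-\epsilon f^*H)$.
* If $A$ is $\ell$-ample and $-F$ is $f$-ample, then $f^*A-\epsilon F$ is $\ell$-ample for small $\epsilon>0$. In particular, finite pullback preserves $\ell$-ampleness.

### 2.2. The vanishing theorem

Let $Y$ be a smooth projective variety of dimension $d$, and let $B$ be a reduced simple normal crossing (snc) divisor. A *stratum* of $(Y,B)$ is either $Y$ or an irreducible component of an intersection of components of $B$. A level function is *adapted* to $B$ if every $Y_j$ is a union of strata.

Fix a line bundle $L$ on $Y$. For a $\mathbb Q$-divisor $x$ supported on $B$, put
$$\mathcal F^p(x)=\Omega_Y^p(\log B)\otimes L^{-1}(\lfloor x\rfloor).$$
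The logarithmic Akizuki–Nakano theorem for $\mathbb Q$-divisors states that
$$L-x\text{ ample}\quad\Longrightarrow\quad H^i(Y,\mathcal F^p(x))=0\ \text{ for }p+i<d. \tag{1}$$
This is the Serre dual of [AMPW, Theorem 2.1.1], with $G=D$ in their notation. It goes back to Esnault and Viehweg [EV, §6].

**Theorem 2.1.** Let $\ell\le q$ be a level function adapted to $B$. If $L-x$ is $\ell$-ample, then
$$H^i(Y,\mathcal F^p(x))=0\qquad\text{for }p+i<d-q.$$

**Lemma 2.2 (wall crossing).** Let $\ell$ be adapted to $B$, and let $E$ be a component of $B$ on which $\ell\le q-1$. Let $x'=x+tE$ with $t\ge0$. If $(L-x)|_E$ and $(L-x')|_E$ are $\ell$-ample, then
$$H^i(Y,\mathcal F^p(x))\longrightarrow H^i(Y,\mathcal F^p(x'))$$
is an isomorphism for $p+i<d-q$.

We prove the two statements together by induction on $d$. The case $d=0$ is trivial.

*Theorem 2.1 in dimension $d-1$ implies Lemma 2.2 in dimension $d$.*

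The quotient $\mathcal F^p(x')/\mathcal F^p(x)$ has a finite filtration with graded pieces $\mathcal F^p(z)|_E$. Here $z$ lies on the segment from $x$ to $x'$, and its coefficient $m$ along $E$ is an integer. Put
$$B_E=(B-E)|_E,\qquad L_E=L(-mE)|_E,\qquad z_E=(z-mE)|_E.$$
Then $\ell|_E$ is adapted to $B_E$, and $L_E-z_E=(L-z)|_E$ is $\ell$-ample by convexity. Since $B$ is snc, we have $\lfloor z_E\rfloor=\lfloor z-mE\rfloor|_E$. The residue sequence therefore reads
$$0\to\mathcal F_E^p(z_E)\to\mathcal F^p(z)|_E\to\mathcal F_E^{p-1}(z_E)\to0,$$
where the outer terms are formed from $(E,B_E,L_E)$. By Theorem 2.1 on $E$, both have vanishing $H^i$ for $p+i<(d-1)-(q-1)=d-q$. Hence so does $\mathcal F^p(x')/\mathcal F^p(x)$, and the lemma follows from the long exact sequence.

*Lemma 2.2 in dimension $d$ implies Theorem 2.1 in dimension $d$.*

We may assume $q=\max\ell$. Then $Z=Y_{q-1}$ is a proper closed subset, possibly empty, and it is contained in $B$. Write $L-x=H+N$ with $H$ ample and $N$ $\ell$-semiample. A multiple of $N$ is globally generated on $Y\setminus Z$, so it defines a morphism $\phi:Y\setminus Z\to\mathbb P^r$.

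*Step 1: blowing up.* By Hironaka's principalization theorem, there is a sequence of blow-ups $\mu:Y'\to Y$ with smooth centres lying over $Z$ such that:

* $\phi$ extends to $Y'$;
* $B'=\mu^{-1}(B)_{\rm red}$ is snc;
* $\mu^{-1}(Y_j)$ is a divisor for each $j<q$.

So $\ell$ is adapted to $B'$. Since $\phi$ extends, there is a divisor $G$ supported on $\mu^{-1}(Z)$ with $\mu^*N-G$ semiample. Choose an effective exceptional divisor $F$ with $\mu^*H-F$ ample, and so small that $\lfloor\mu^*x+F\rfloor=\lfloor\mu^*x\rfloor$. Put
$$x_0=\mu^*x+F,\qquad x_1=x_0+G.$$
Then $\mu^*L-x_0$ is $\ell$-ample and $\mu^*L-x_1$ is ample.

*Step 2: vanishing on $Y'$.* The set of $z$ for which $\mu^*L-z$ is $\ell$-ample contains a neighbourhood of the segment from $x_0$ to $x_1$. We can therefore pass from $x_0$ to $x_1$ inside this set in finitely many steps, each changing the coefficient of one component of $G$. On these components $\ell\le q-1$. Lemma 2.2 at each step, and (1) at $x_1$, give
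$$H^i(Y',\mathcal F')=0\quad\text{for }p+i<d-q,$$
where $\mathcal F'=\Omega^p_{Y'}(\log B')\otimes\mu^*L^{-1}(\lfloor\mu^*x\rfloor)$.

*Step 3: descent to $Y$.* Write $\mathcal F=\mathcal F^p(x)$. For any divisor $y$ we have $\mu^*\lfloor y\rfloor\le\lfloor\mu^*y\rfloor$. Thus pullback of forms gives a map $\mu^*\mathcal F\to\mathcal F'$. For small $\epsilon>0$,
$$\mathcal F^\vee\otimes\omega_Y=\Omega_Y^{d-p}(\log B)\otimes L(\lfloor-x-\epsilon B\rfloor),$$
$$\mathcal F'^\vee\otimes\omega_{Y'}=\Omega_{Y'}^{d-p}(\log B')\otimes\mu^*L(\lfloor\mu^*(-x-\epsilon B)\rfloor).$$
So pullback of forms also gives a map $\mu^*(\mathcal F^\vee\otimes\omega_Y)\to\mathcal F'^\vee\otimes\omega_{Y'}$. The two maps are compatible with the wedge product, and $H^d(Y,\omega_Y)\to H^d(Y',\omega_{Y'})$ is an isomorphism. Hence they preserve the Serre duality pairing. It follows that $H^i(Y,\mathcal F)\to H^i(Y',\mathcal F')$ is injective, which completes the proof. ∎

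**Corollary 2.3.** Let $W$ be a projective scheme with a level function $\ell\le q$, and let $A$ be an $\ell$-ample line bundle. For every coherent sheaf $\mathcal G$,
$$H^j(W,\mathcal G\otimes A^m)=0\qquad\text{for }j>q\text{ and }m\gg0.$$

*Proof.* We use induction on $\dim W$. By filtering $\mathcal G$, we may assume that $W$ is integral. Choose a resolution by blow-ups $\mu:Y\to W$, an snc divisor $B$ to which $\ell$ is adapted, and an effective divisor $F$ supported on $B$ with $-F$ $\mu$-ample.

Fix an ample line bundle $H$ on $W$ and an integer $s$. For $m\gg0$ the class $mA-sH$ is $\ell$-ample. Then so is $\mu^*(mA-sH)-\epsilon F$ for small $\epsilon>0$. Apply Theorem 2.1 with $p=0$ and $x=\epsilon F$. By Serre duality and Grauert–Riemenschneider vanishing,
$$H^j(W,\mu_*\omega_Y\otimes H^{-s}\otimes A^m)=0\qquad(j>q,\ m\gg0).$$

For $s\gg0$ the sheaf $\mathcal Hom(\mu_*\omega_Y,\mathcal G)\otimes H^s$ is globally generated. So there is a generically surjective map
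$$(\mu_*\omega_Y\otimes H^{-s})^{\oplus r}\to\mathcal G.$$
Now use descending induction on $j>q$, for all coherent sheaves at once. The assertion in degree $j+1$ for the kernel gives the assertion in degree $j$ for the image. It holds for the cokernel because that has smaller support. Hence it holds for $\mathcal G$. ∎

## 3. Positivity of the conormal bundle of the boundary

Let $\lambda$, $\psi_i$, $\delta$ and $\kappa$ denote the Hodge class, the cotangent classes, the total boundary and the Arbarello–Cornalba class $\kappa_1$ of $\overline{\mathcal M}_{g,n}$. We regard them as divisor classes on $\overline M_{g,n}$, and use the following known facts.

**(F1)** Under the map $\pi$ forgetting the last point, $\lambda=\pi^*\lambda$ and $\kappa=\pi^*\kappa+\psi_{n+1}$. Under a gluing map, $\lambda$ and $\kappa$ pull back to the sums of the corresponding classes on the factors. On $\overline M_g$ we have $\kappa=12\lambda-\delta$. In genus $0$ we have $\lambda=0$, and in genus $1$ we have $12\lambda=\delta_{\rm irr}$. See [ACG].

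**(F2)** The class $\kappa$ is ample on $\overline M_{g,n}$ [Co].

**(F3)** Each $\psi_i$ is nef and big, and every subvariety on which it is not big lies in the boundary [Ke, Theorem 0.4].

The augmented base locus of a nef divisor is the union of the positive-dimensional subvarieties on which it is not big ([Na], and [Bi] for singular varieties). So (F3) implies that $\psi_1$ is ample on the open variety $M_{h,1}$ for $h\ge2$.

For a stable pointed curve $C$ whose components have geometric genera $g_v$, define
$$\ell(C)=\sum_v\max\{2g_v-1,0\}.$$
Contracting an edge of the dual graph never decreases this number, so $\ell$ is a level function. On $\overline M_g$, with $g\ge2$, it equals $2g-1$ on $M_g$ and is at most $2g-2$ on the boundary.

On $\overline M_{h,m}$ the maximum of $\ell$ is attained exactly on the open set $M_{h,m}^{\rm rt}$ of curves having a component of geometric genus $h$. For $h=0$ this is all of $\overline M_{0,m}$. For $h\ge2$ it is the preimage of $M_h$.

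**Lemma 3.1.** For $m\ge1$, the class $\kappa-12\lambda$ is ample on $M_{h,m}^{\rm rt}$.

*Proof.* If $h\le1$, then $\lambda$ vanishes on $M^{\rm rt}_{h,m}$ and (F2) applies.

Let $h\ge2$. Write $\hat\psi_j$ for the pullback of $\psi_j$ from $\overline M_{h,j}$, and $\hat\kappa$ for the pullback of $\kappa$ from $\overline M_h$. By (F1), $\kappa=\hat\kappa+\sum_{j=1}^m\hat\psi_j$, and $\hat\kappa=12\lambda$ on $M_{h,m}^{\rm rt}$. On this open set, therefore,
$$\kappa-12\lambda=\sum_{j=1}^m\hat\psi_j=\Big[\epsilon\kappa+(1-\epsilon)\sum_{j\ge2}\hat\psi_j\Big]+\Big[(1-\epsilon)\hat\psi_1-\epsilon\hat\kappa\Big].$$
For $0<\epsilon<1$ the first bracket is ample on $\overline M_{h,m}$, by (F2) and (F3). For small $\epsilon$ the second is pulled back from an ample class on $M_{h,1}$, so it is semiample on $M_{h,m}^{\rm rt}$. ∎

**Proposition 3.2.** Let $g\ge2$. The restriction of $-\delta$ to the boundary $\overline M_g\setminus M_g$ is $\ell$-ample. On $\overline M_g$, the class $-\delta$ is $\ell$-semiample.

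*Proof.* For a stable graph $\Gamma$ with at least one edge, consider the finite gluing map
$$\xi_\Gamma:\overline M_\Gamma=\prod_v\overline M_{g_v,n_v}\to\overline M_g.$$
Every $n_v$ is positive. By (F1), $\xi_\Gamma^*(-\delta)$ is the sum of the classes $\kappa-12\lambda$ of the factors. By Lemma 3.1 it is ample on $M_\Gamma^{\rm rt}=\prod_vM_{g_v,n_v}^{\rm rt}$. There are finitely many graphs, so we can choose a small ample divisor $H$ on $\overline M_g$ such that $\xi_\Gamma^*(-\delta-H)$ is ample on $M_\Gamma^{\rm rt}$ for every $\Gamma$.

Let $V$ be a normal variety mapping to the boundary, with $\ell$ constant on $V$. Let $\Gamma$ be the dual graph at a general point of $V$. Some component $V'$ of $V\times_{\overline M_g}\overline M_\Gamma$ is finite and surjective over $V$. At every point of $V'$ the level equals the maximum of $\ell$ on $\overline M_\Gamma$, so $V'$ maps into $M_\Gamma^{\rm rt}$. Thus $-\delta-H$ is semiample on $V'$, and hence on $V$ by (N).

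This proves the first assertion. The second follows because the only other level set is $M_g$, where $\delta$ is trivial. ∎

**Proposition 3.3.** For $g\ge2$ and $n\ge0$ there is a level function $\ell_n\le q(g,n)$ on $\overline M_{g,n}$, equal to $q(g,n)$ on $M_{g,n}$, for which $-\delta$ is $\ell_n$-nef.

*Proof.* For $n=0$ this is Proposition 3.2. For $n=1$, pull back from $\overline M_g$.

Let $n\ge1$, and consider $\pi:\overline M_{g,n+1}\to\overline M_{g,n}$. We have $\delta=\pi^*\delta+\Sigma$, where $\Sigma$ is the sum of the $n$ disjoint tautological sections. Let $e$ be $0$ on $\Sigma$ and $1$ elsewhere, and put
$$\ell_{n+1}=\ell_n\circ\pi+e.$$
This is a level function with the required values.

Suppose $\ell_{n+1}$ is constant on a variety $V$. Then both summands are constant, since both attain their maxima at the generic point of $V$. Hence $-\pi^*\delta$ is $\ell_{n+1}$-nef, and $V$ maps either into $\Sigma$ or into its complement. The class $-\Sigma$ is trivial on the complement, and restricts to the nef class $\psi_i$ on the $i$-th section. So $-\Sigma$ is $\ell_{n+1}$-nef as well. ∎

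## 4. Proof of Theorem B

Let $f:U\to M_{g,n}$ be the given proper morphism.

**(1)** Embed $U$ in projective space by a power of $L$ and take its closure. Blowing up outside $U$, we obtain a smooth projective variety $Y\supset U$ such that:

* $B=Y\setminus U$ is an snc divisor;
* $f$ extends to $Y\to\overline M_{g,n}$, and $\ell_n$ is adapted to $B$;
* for an extension of $L$ to $Y$, the class $L-x$ is ample for some $x$ supported on $B$.

Since $f$ is proper, $U$ is the full preimage of $M_{g,n}$ in $Y$. So the effective divisor $D=f^*\delta$ has support exactly $B$. By Proposition 3.3, $L-x-kD$ is $\ell_n$-ample for all $k\ge0$. Theorem 2.1 now gives, for $p+i<c$,
$$H^i(U,\Omega_U^p\otimes L^{-1})=\varinjlim_kH^i(Y,\mathcal F^p(x+kD))=0.$$
The first equality holds because $U\hookrightarrow Y$ is affine and cohomology commutes with filtered colimits.

**(2)** Let $Y$ be a projective resolution of the given compactification on which $f$ extends, and let $U'\subset Y$ be the preimage of $U$. Extend the pullback of $L$ to a line bundle on $Y$, again denoted $L$. By hypothesis, $L-x$ is nef and big for some $x$ supported on $Y\setminus U'$.

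By Kodaira's lemma there is an effective divisor $F$ with $L-x-\epsilon F$ ample for all small $\epsilon>0$. Blow up further and add small exceptional divisors to $F$. We may then assume that $Y\setminus U'$ and the support of $F$ lie in an snc divisor $B$ to which $\ell_n$ is adapted.

As before, $D=f^*\delta$ has support $Y\setminus U'$, and $L-x-\epsilon F-kD$ is $\ell_n$-ample for all $k\ge0$. Choose $\epsilon$ with $\lfloor\epsilon F\rfloor=0$. Since $U'\to U$ is a proper birational morphism of smooth varieties, Theorem 2.1 gives
$$H^i(U,L^{-1})=H^i(U',L^{-1})=\varinjlim_kH^i(Y,\mathcal F^0(x+\epsilon F+kD))=0$$
for $i<c$. ∎

## 5. Proof of Theorem C

Every connected finite étale cover $\mathcal M$ of $\mathcal M_{g,n}$ has a finite étale Galois cover $U$ that is a smooth quasi-projective variety: take one dominating the space of curves with level-3 structure. The cohomology of a vector bundle on $\mathcal M$ is the invariant part of its cohomology on $U$. So for (1) and (3) we may work on such a variety $U$, of dimension $d=3g-3$.

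**A compactification.** Let $\overline U$ be the normalization of $\overline M_g$ in $U$. Choose a sequence of blow-ups $Y\to\overline U$, with centres outside $U$, such that:

* $Y$ is smooth and $B=Y\setminus U$ is snc;
* $\ell$ is adapted to $B$;
* $\mathcal V$ extends to a vector bundle on $Y$.

For the last condition, extend $\mathcal V$ to a coherent sheaf, blow up the appropriate Fitting ideal, and divide by torsion.

Let $f:Y\to\overline M_g$ be the resulting map. There is an effective divisor $F$ supported on $B$ with $-F$ $f$-ample. Let $D$ be a positive multiple of $f^*\delta+\epsilon F$ with integer coefficients, for small $\epsilon>0$. Then $D$ is effective with support $B$. By Proposition 3.2,
$$-D|_D\text{ is }\ell\text{-ample},\qquad\text{and}\qquad\ell\le2g-2\text{ on }D. \tag{2}$$

**Proof of (1).** By Serre duality on the Gorenstein scheme $D$,
$$H^i(D,\mathcal V(kD)|_D)^\vee\cong H^{d-1-i}(D,\omega_D\otimes\mathcal V^\vee(-kD)|_D).$$
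If $i<g-2$, then $d-1-i>2g-2$. So this space vanishes for $k\gg0$, by (2) and Corollary 2.3. Hence
$$H^i(Y,\mathcal V((k-1)D))\to H^i(Y,\mathcal V(kD))$$
is an isomorphism for $i<g-2$ and $k\gg0$. These spaces are finite-dimensional, and their colimit is $H^i(U,\mathcal V)$.

**Proof of (3).** Take $L=\mathcal O_Y$ in §2.2, so that $\mathcal F^p(tD)=\Omega_Y^p(\log B)$ for small $t>0$. Let $t'>t$. By (2), the class $-z|_B$ is $\ell$-ample for all $z$ near the segment from $tD$ to $t'D$. We can pass from $tD$ to $t'D$ through such divisors by increasing one coefficient at a time.

Apply Lemma 2.2 with $q=2g-1$ at each step, and let $t'\to\infty$. This shows that the restriction map
$$H^i(Y,\Omega_Y^p(\log B))\longrightarrow H^i(U,\Omega_U^p)$$
is an isomorphism for $p+i<g-2$. By Deligne [De], the source is $\operatorname{gr}_F^pH^{p+i}(U,\mathbb C)$. The resulting isomorphism does not depend on the compactification, since any two are dominated by a third. It is therefore Galois-equivariant, and we may take invariants.

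**Proof of (2).** Pushing $\mathcal V$ forward, we may assume $\mathcal M=\mathcal M_g$. Put $c=g-2$. The stack $\mathcal M_g$ is the quotient of a smooth quasi-projective variety by a finite group. So every coherent sheaf $\mathcal G$ on it has a finite resolution by vector bundles. By (1), $\operatorname{Ext}^i(\mathcal G,\mathcal V)$ is then finite-dimensional for $i<c$.

Let $\mathcal H\subset\mathcal M_g$ be the hyperelliptic locus, with ideal sheaf $I$ and normal bundle $\mathcal N$. It is a smooth closed substack of codimension $c$, and its coarse space $M_{0,2g+2}/S_{2g+2}$ is affine. Its generic stabilizer is generated by the hyperelliptic involution $\iota$, which acts by $-1$ on $\mathcal N$.

In the exact sequence
$$\operatorname{Ext}^{c-1}(I^2,\mathcal V)\to\operatorname{Ext}^c(\mathcal O/I^2,\mathcal V)\to H^c(\mathcal M_g,\mathcal V),$$
the first term is finite-dimensional. It suffices to show that the second is not.

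Put $\mathcal W=\mathcal V|_{\mathcal H}\otimes\det\mathcal N$. The sheaves $\mathcal Ext^j(\mathcal O/I,\mathcal V)$ and $\mathcal Ext^j(I/I^2,\mathcal V)$ vanish for $j\ne c$. For $j=c$ they are $\mathcal W$ and $\mathcal W\otimes\mathcal N$, respectively. Since $\mathcal H$ has no higher coherent cohomology, we obtain
$$0\to H^0(\mathcal H,\mathcal W)\to\operatorname{Ext}^c(\mathcal O/I^2,\mathcal V)\to H^0(\mathcal H,\mathcal W\otimes\mathcal N)\to0.$$
At least one of $\mathcal W$ and $\mathcal W\otimes\mathcal N$ has nonzero $\iota$-invariant part. Its direct image on the coarse space is a coherent sheaf of positive rank on a positive-dimensional affine variety. It therefore has an infinite-dimensional space of sections. ∎

## 6. Proof of Theorem A

**(1)** As in §5, we may replace $\mathcal M$ by a smooth quasi-projective variety $U$. We follow Hacking's reduction to a line bundle [Ha]. Let $\pi:\mathcal C\to U$ be the family of curves, let $\Sigma$ be the sum of the marked sections, and put $L=\omega_\pi(\Sigma)$. Then $\pi_*L^{-1}=0$, and the Kodaira–Spencer map identifies $T_U$ with $R^1\pi_*L^{-1}$. Hence
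$$H^i(U,T_U)=H^{i+1}(\mathcal C,L^{-1}).$$

The variety $\mathcal C$ is smooth and is proper over $M_{g,n}$. The normalization of $\overline M_{g,n+1}$ in $\mathcal C$ is a projective compactification of $\mathcal C$. On it, the class of $L$ extends to the pullback of $\psi_{n+1}$, which is nef and big. By Theorem B(2), the group above vanishes for $i<\dim U-q(g,n)$. This bound is $g-2$ for $n=0$ and $g-1$ for $n\ge1$.

**(2)** Part (1) gives rigidity for $g\ge4$, and for $g=3$ with $n\ge1$. If $g\le1$ or $(g,n)=(2,0)$, the coarse space is affine, so $H^1(T)=0$. Theorem C(2) shows that $H^1(\mathcal M_3,T)$ is infinite-dimensional. Two cases remain.

*The case $(2,1)$.* Push forward the tangent sequence of $\pi:\mathcal M_{2,1}\to\mathcal M_2$. Its connecting map is the Kodaira–Spencer isomorphism, so
$$\pi_*T=0,\qquad R^1\pi_*T=R^1\pi_*\mathcal O\otimes T_{\mathcal M_2}.$$
The hyperelliptic involution $\iota$ acts by $-1$ on the first factor and trivially on the second. So this bundle has no sections, and $H^1(\mathcal M_{2,1},T)=0$.

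*The case $(2,n)$ with $n\ge2$.* The morphism $\mathcal M_{2,n}\to\mathcal M_{2,1}$ is affine, and $M_2$ is affine. Hence $H^2$ vanishes on coherent sheaves on $\mathcal M_{2,n}$, and $H^1$ preserves surjections.

Fix a genus 2 curve $C$ with $\operatorname{Aut}C=\langle\iota\rangle$. Let $P_n\subset C^n$ be the complement of the diagonals. The tangent bundle of $\mathcal M_{2,n}$ surjects onto the pullback of $T_{\mathcal M_2}$, which is trivial on the closed substack $[P_n/\iota]$. It therefore suffices to show that $H^1(P_n,\mathcal O)^\iota$ is infinite-dimensional.

For $n=2$, use the sequences
$$0\to\mathcal O((k-1)\Delta)\to\mathcal O(k\Delta)\to T_C^{k}\to0\qquad(k\ge1)$$
on $C\times C$. Since $H^0(T_C^k)=0$, the maps $H^1(\mathcal O((k-1)\Delta))\to H^1(\mathcal O(k\Delta))$ are injective. The numbers $h^2(\mathcal O(k\Delta))$ are nonincreasing, so for $k\gg0$ the cokernel of this map is
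$$H^1(C,T_C^k)=H^0(C,\omega_C^{k+1})^\vee.$$
For odd $k$ this has nonzero $\iota$-invariants. Passing to the colimit settles $n=2$.

For larger $n$, it suffices to show that $H^1(P_n,\mathcal O)\to H^1(P_{n+1},\mathcal O)$ is injective. Let $T_j$ be the pullback of $T_C$ from the $j$-th factor. We claim that
$$H^0(P_n,T_1^{k_1}\otimes\dots\otimes T_n^{k_n})=0\quad\text{if the }k_j\ge0\text{ are not all zero}. \tag{3}$$
This is clear for $n=1$, and we proceed by induction. Suppose a section on $P_{n+1}\subset P_n\times C$ has a pole along a diagonal $x_{n+1}=x_j$. Its leading coefficient is then a nonzero section on $P_n$ of a bundle of the same form, which is impossible. So the section extends to $P_n\times C$, where it vanishes by the Künneth formula. This proves (3).

Let $\rho:P_{n+1}\to P_n$ be the projection, which is affine. Taking polar parts along the diagonals embeds $\rho_*\mathcal O/\mathcal O$ in a sheaf that has an increasing filtration with graded pieces $\bigoplus_jT_j^k$, $k\ge1$. By (3), $H^0(\rho_*\mathcal O/\mathcal O)=0$. This gives the required injectivity.

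**(3)** For $g\ge5$, the locus of curves with nontrivial automorphisms has codimension $g-2\ge3$. Hence the tangent sheaf of $M_g$ is the direct image of $T_{\mathcal M_g}$, and $H^1(M_g,T_{M_g})=0$ by (1). Quotient singularities that are smooth in codimension two are rigid [Sc], so $\mathcal Ext^1(\Omega_{M_g},\mathcal O)=0$. The local-to-global sequence gives $\operatorname{Ext}^1(\Omega_{M_g},\mathcal O)=0$. ∎

## 7. Proof of Corollary D

**(1)** By the Madsen–Weiss theorem [MW], with the stable range of [Bo, RW], we have $H^*(\mathcal M_g,\mathbb C)=\mathbb C[\kappa_1,\kappa_2,\dots]$ in degrees at most $(2g-2)/3$. The class $\kappa_j$ has Hodge type $(j,j)$. Now apply Theorem C(3).

For the last assertion, note that holomorphic forms on $\mathcal M_g$ are algebraic when $g\ge3$. Indeed, a level cover has a normal projective Satake compactification with boundary of codimension two. Hartogs extension and GAGA then apply to the reflexive extension of $\Omega^p$.

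**(2)** Let $Z\subset M_g$ be a closed affine subvariety. Embed $Z$ in $\mathbb A^r$, resolve its closure in $\mathbb P^r$, and let $U$ be the preimage of $Z$. The pullback of $\mathcal O(1)$ is nef and big, and it is trivial on $U$. So Theorem B(2) applies to $L=\mathcal O_U$. Since $H^0(U,\mathcal O_U)\ne0$, we get $\dim Z\le2g-1$. The hyperelliptic locus is closed and affine of dimension $2g-1$. ∎
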